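\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\e}{\mathbf{e}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{\bf Explicit expression for the exponents and harmonic functions of walks in unions of octants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The simple walk on $\mathbb{Z}^3$ confined to a union of octants has a scaling limit governed by the Dirichlet eigenvalues of a spherical polygon. For the walk avoiding one octant, a three-dimensional counterpart of Gessel's walks, the first eigenvalue gives the exponent $0.45417\ldots$ of Fichera's corner, so far known only numerically. We find an operator commuting with the Dirichlet Laplacian. From it we obtain explicit series for a basis of eigenfunctions, and a finite system of equations characterizing the eigenvalues. This is done for every connected union of octants but one, and in particular for all those bounded by a simple polygon.
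\end{abstract}

\noindent{\it AMS Subject Classification: primary 05A16, 35P05; secondary 33C55, 60J65}

\section{Introduction}

Up to a linear change of coordinates, Gessel's walks are the nearest-neighbour walks on $\mathbb{Z}^2$ kept in a wedge of angle $3\pi/4$, that is, in one half of the complement of a quadrant. Kurkova and Raschel \cite{KR} expressed their generating function by conformal gluing, and Bostan and Kauers \cite{BK} proved it algebraic. Bousquet-M\'elou \cite{BM} then counted the walks avoiding a quadrant. This article treats the corresponding cones in dimension three, in the scaling limit.

Let $\mathscr{C}\neq\mathbb{R}^3$ be the interior of a union of closed octants, assumed connected, and let $\Omega$ be its trace on the unit sphere. With $\Delta$ the spherical Laplacian, consider the problem
\begin{equation}\label{dir}
-\Delta u=\lambda u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad \lambda=\nu(\nu+1),\quad \nu>0.
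\end{equation}
Each solution gives a harmonic function $h(x)=|x|^{\nu}u(x/|x|)$ on $\mathscr{C}$. For the first eigenvalue, the probability that Brownian motion started at $x$ stays in $\mathscr{C}$ up to time $t$ is equivalent to
\begin{equation}\label{surv}
c\,h(x)\,t^{-\nu/2},\qquad t\to\infty,
\end{equation}
and the whole spectrum yields the transition density of the killed process \cite{BS}. The first eigenvalue also governs the asymptotic enumeration of lattice walks, see \cite{DW} and Proposition~\ref{lattice} below.

In the plane, the exponent is $\pi$ divided by the angle of the wedge. In space, computing it is a major obstacle to the asymptotic theory of walks in cones, see Bogosel, Perrollaz, Raschel and Trotignon \cite{BPRT}. Closed forms exist for Weyl chambers \cite{GHR} and for products of cones of lower dimension. Other cones have mostly been studied numerically \cite{BPRT,DS}.

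Up to isometry there are twelve cones $\mathscr{C}$. In five of them the variables separate in polar coordinates. To our knowledge, none of the other seven has been solved. The best known is the complement of an octant. It arises for lattice walks in \cite[Section~4]{Mus}, and much earlier in electrostatics, since its exponent $\nu\approx0.45417$ describes the field near the vertex of a conducting cube. It is named after Fichera \cite{Fic} and remains a benchmark for numerical methods, see e.g.\ \cite{HLXZ}.

Here we solve (\ref{dir}) for six of these seven cones, Fichera's included. The remaining one has a boundary which touches itself along an edge. Our results therefore cover every vertex of a polyhedron whose boundary is a surface with faces parallel to the coordinate planes.

The closest earlier work is by Biroli \cite{Bir}. He found a hidden symmetry of the spherical triangle with angles $2\pi/3$, which is attached to the three-dimensional Kreweras walks, and deduced a recurrence and a transcendental equation for its exponent. Our approach is of the same kind. Applying infinitesimal isometries to a solution with singular points, and cancelling the excess singularities, is an idea of Sato, Miwa and Jimbo \cite{SMJ}; Shanin \cite{Sha} used it on the sphere with a cut. Polynomials in the angular momenta occur as conserved quantities in Weyl chambers, see \cite{CL}. Let us sketch the method.

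First, near each point where a coordinate axis meets the sphere, an eigenfunction is a series of Ferrers functions, as in \cite{DS}. At a corner of angle $3\pi/2$ the orders are $2/3,4/3,2,8/3,\ldots$

Second, every polynomial in the squares of the three infinitesimal rotations preserves the equation and the boundary condition on the sides. In general it lowers the orders below zero, and so produces unbounded functions. We exhibit a combination for which all the unbounded terms cancel.

Third, for an eigenfunction of this combination the coefficients of the series obey a linear recurrence. Only finitely many of them remain free, and the series glue together as soon as finitely many of their derivatives agree.

Compared with the Kreweras triangle, our domains are not convex, and up to four singular orders must be dealt with at each corner. For Fichera's corner this takes an operator of order six which, like Dunkl's operators \cite{Dun}, also involves reflections. The outcome resembles the classical solution for a plane sector by Lam\'e functions \cite{KL}: the exponent and one auxiliary constant are roots of explicit transcendental equations. We do not decide whether the exponent is rational, and we give no formula for the lattice generating function itself.

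\section{Reduction to linear recurrences}\label{reduc}

\noindent{\bf Assumption.} Unless otherwise stated, $\lambda=\nu(\nu+1)$ is fixed, with $\nu>0$.

\medskip

We call \emph{poles} the six points $\pm\e_1,\pm\e_2,\pm\e_3$, and \emph{sides} the open arcs of $\partial\Omega$ between adjacent poles. For a pole $A$, let $\Omega_A$ be the part of $\Omega$ in the open hemisphere centred at $A$. If it is not empty, it is the whole hemisphere, a sector of angle $\pi/2$, $\pi$ or $3\pi/2$, or the union of two sectors of angle $\pi/2$. The pole is \emph{re-entrant} if the angle is $3\pi/2$. An axis is \emph{singular} if it carries a re-entrant pole.

\begin{lem}\label{types}
Up to a signed permutation of the coordinates, one of the following holds.
\begin{enumerate}
\item[{\rm I.}] The third axis is not singular.
\item[{\rm II.}] The three axes are singular, and $\mathscr{C}$ is invariant under all permutations of the coordinates.
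\item[{\rm III.}] $\mathscr{C}$ is the complement of the octants $(++-)$, $(--+)$ and $(---)$.
\end{enumerate}
In case {\rm III}, $\partial\Omega$ is not a simple curve.
\end{lem}

\begin{proof}
If the three axes are singular, we may assume that $\e_1,\e_2,\e_3$ are re-entrant. Encode an octant by the set of its positive coordinates. Each $a\in\{1,2,3\}$ belongs to exactly one omitted octant. The omitted octants thus form a partition of $\{1,2,3\}$, possibly completed by $\emptyset$. Partitions with one or three blocks give case II. The partition $\{1,2\},\{3\}$ alone consists of two opposite octants, which is case II after changing the sign of $x_3$. Adding $\emptyset$ gives case III, where two sectors meet at $-\e_3$.
\end{proof}

\emph{From now on, $\mathscr{C}$ is of type {\rm I} or {\rm II}.} Fichera's cone $\mathbb{R}^3\setminus[0,\infty[^3$ is of type~II.

Let $D_a=(x\times\nabla)_a$, $J_a=-\imath D_a$ and $\Lambda=J_1^2+J_2^2+J_3^2=-\Delta$. The operators $J_a^2$ are real. They commute with $\Lambda$ and with the reflections in the coordinate planes, and signed permutations of the coordinates permute them. It is therefore enough to describe their action in polar coordinates $(\theta,\varphi)$ centred at $\e_3$, with $\varphi=0$ towards $\e_1$.

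For real $m$, set $p_m=m(m+1)-\lambda$ and $Y_m=P_\nu^{-m}(\cos\theta)\exp(\imath m\varphi)$, where
\begin{equation*}
P_\nu^{-m}(\cos\theta)=\tan^m(\theta/2)\sum_{k\geq0}\frac{p_0p_1\cdots p_{k-1}}{k!\,\Gamma(m+k+1)}\sin^{2k}(\theta/2)
\end{equation*}
is the Ferrers function \cite[14.3.1]{DLMF}. We have $\Lambda Y_m=\lambda Y_m$ and, by \cite[14.9.3]{DLMF},
\begin{equation}\label{fold}
Y_{-k}=p_0\cdots p_{k-1}\overline{Y_k},\qquad k=1,2,\ldots
\end{equation}
The series shows that, uniformly for $\theta\leq\pi/2$ and $\lambda$ in a compact subset of $\mathbb{C}$,
\begin{equation}\label{large}
P_\nu^{-m}(\cos\theta)=\frac{\tan^m(\theta/2)}{\Gamma(m+1)}\big(1+O(1/m)\big),\qquad m\to\infty.
\end{equation}

\begin{lem}\label{ladder}
We have $J_3Y_m=mY_m$ and
\begin{equation*}
J_1^{2k}Y_m=\sum_n h_{k,n}(m)Y_{m+n},\qquad J_2^{2k}Y_m=\sum_n(-1)^{n/2}h_{k,n}(m)Y_{m+n},
\end{equation*}
where $n$ is even, $|n|\leq2k$, and $h_{k,n}$ is a real polynomial in $(m,\lambda)$ of degree at most $2k+n$ in $m$. For $n>0$, $h_{k,n}(m)=p_m\cdots p_{m+n-1}h_{k,-n}(m+n)$. With $z=\lambda-m^2$,
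\begin{align*}
h_{1,-2}&=1/4, & h_{1,0}&=z/2,\\
h_{2,-4}&=1/16, & h_{2,-2}&=[\lambda-1-(m-1)^2]/4,\\
h_{2,0}&=(3z^2-2z+3m^2)/8, & h_{3,-4}&=[3\lambda-8-3(m-2)^2]/32,
\end{align*}
and $h_{3,0}=(5z^3-10z^2+8z+25m^2z-20m^2)/16$.
\end{lem}

\begin{proof}
The operators $J_\pm=J_1\pm\imath J_2=\exp(\pm\imath\varphi)(\pm\partial_\theta+\imath\cot\theta\,\partial_\varphi)$ commute with $\Lambda$ and satisfy $J_\mp J_\pm=\Lambda-J_3(J_3\pm1)$. Comparing the expansions at $\theta=0$ gives $J_-Y_m=-Y_{m-1}$ for $2m\notin\mathbb{Z}$, hence for all $m$ by continuity. It follows that $J_+Y_m=p_mY_{m+1}$.

Expand $J_1^{2k}=4^{-k}(J_++J_-)^{2k}$ as a sum over paths with $2k$ steps $\pm1$ starting at $m$. A path ending at $m+n$ acts as $J_\pm^{|n|}$ multiplied by a weight. Each pair of opposite steps on an edge $\{j,j+1\}$ contributes to this weight the factor $-p_j=\lambda+1/4-(j+1/2)^2$. This gives the bound on the degree, and reversing the paths gives the formula for $n>0$. The paths with a single upward step give
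\begin{equation*}
h_{k,2-2k}(m)=-4^{-k}(p_m+p_{m-1}+\cdots+p_{m-2k+1}),
\end{equation*}
whence $h_{1,0}$, $h_{2,-2}$ and $h_{3,-4}$. The paths returning to $m$ for the first time after $2$, $4$ and $6$ steps have total weights
\begin{equation*}
w_1=2z,\qquad w_2=2z^2-4z+6m^2,\qquad w_3=4z^3-24z^2+32z+m^2(76z-80).
\end{equation*}
Then $16h_{2,0}=w_1^2+w_2$ and $64h_{3,0}=w_1^3+2w_1w_2+w_3$. Finally, $J_2=(J_+-J_-)/(2\imath)$ accounts for the signs.
\end{proof}

A \emph{mode of order $m$} at a pole $A$ is a function on $\Omega_A$ of the following kind. If $\Omega_A$ is a hemisphere, it is a real combination of $C_m=\operatorname{Re}Y_m$ and $S_m=\operatorname{Im}Y_m$, with $m\in\{0,1,2,\ldots\}$. Otherwise, on each sector $0<\varphi<\alpha$ it is a real multiple of $S_m$, with $m$ a positive multiple of $\pi/\alpha$. The polar coordinates are centred at $A$, and $\varphi=0$ always points to another pole. Non-integer orders occur only at re-entrant poles.

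Let $\mathscr{E}_\lambda$ be the space of bounded real solutions of $\Lambda u=\lambda u$ in $\Omega$ that vanish continuously on the sides. They extend analytically across the sides by odd reflection.

\begin{lem}\label{expansion}
On each $\Omega_A$, a function $u\in\mathscr{E}_\lambda$ is the sum of a unique series of modes, which can be differentiated term by term for $0<\theta<\pi/2$. Its coefficients satisfy
\begin{equation}\label{growth}
a_m/\Gamma(m+1)=O\big((1+\epsilon)^m\big),\qquad\forall\epsilon>0.
\end{equation}
Conversely, a series of modes satisfying (\ref{growth}) converges on $\Omega_A$ to a solution of $\Lambda u=\lambda u$, uniformly for $\theta\leq\theta_0<\pi/2$.
\end{lem}

\begin{proof}
After odd reflections, $u$ is smooth and periodic in $\varphi$ for $0<\theta<\pi/2$. Its Fourier coefficient of frequency $m$ solves Legendre's equation and is bounded at $\theta=0$. It is therefore a multiple of $P_\nu^{-m}(\cos\theta)$. Both (\ref{growth}) and the converse follow from (\ref{large}).
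\end{proof}

In particular, $u\in\mathscr{E}_\lambda$ tends to $0$ at the poles of $\partial\Omega$, where its gradient is $O(\theta^{-1/3})$. Thus $\mathscr{E}_\lambda$ is the usual, finite-dimensional, eigenspace of (\ref{dir}).

We now introduce the main object of the article. In type I, we set
\begin{equation}\label{HI}
H=J_1^2J_2^2+J_2^2J_1^2-\tfrac{20}{9}\big(J_1^2+J_2^2\big).
\end{equation}
In type II, let $s_a$ be the exchange of the two coordinates other than $x_a$, acting on functions by composition. With $R_a=J_a^4-(\Lambda-\frac{10}{9})J_a^2$, we set
\begin{equation}\label{HII}
H=\sum_{a=1}^{3}\Big[J_a^6+R_a\big(\tfrac{17}{3}-\tfrac32\Lambda+s_1+s_2+s_3-2s_a\big)\Big].
\end{equation}
The operator (\ref{HII}) commutes with all permutations of the coordinates. We also define
\begin{align*}
N&=4,& \ell&=2,& \mathscr{A}&=\{\pm\e_1,\pm\e_2\}&&\text{in type I},\\
N&=6,& \ell&=4,& \mathscr{A}&=\{\pm\e_1,\pm\e_2,\pm\e_3\}&&\text{in type II}.
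\end{align*}

A permutation carries modes at one pole to modes of the same order at the image pole. By Lemma~\ref{ladder}, $H$ can thus be applied to a mode. The result could a priori contain unbounded terms.

\begin{lem}\label{cancel}
The image of a mode under $H$ is a finite sum of modes.
\end{lem}

\begin{proof}
Orders are shifted by even integers, and $2$ is a multiple of $\pi/\alpha$ for each possible angle $\alpha$. Terms of negative integer order are modes by (\ref{fold}), and $S_0=0$. We only have to exclude negative non-integer orders at re-entrant poles.

In type I, such a pole belongs to $\mathscr{A}$. At any pole of $\mathscr{A}$, Lemma~\ref{ladder} gives
\begin{multline}\label{actionI}
HY_m=\pm\tfrac12\big[(m-1)^2-\tfrac19\big]Y_{m-2}
+\big[(m^2-\tfrac{10}{9})(\lambda-m^2)-\tfrac{20}{9}m^2\big]Y_m\\
\pm\tfrac12\big[(m+1)^2-\tfrac19\big]p_mp_{m+1}Y_{m+2},
\end{multline}
where the sign depends on the origin of $\varphi$. The first coefficient vanishes for $m=2/3$ and $m=4/3$, as required.

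In type II, we may look at a pole of the third axis. The operators $J_3^6$ and $R_3$ preserve the order. In $J_1^6+J_2^6$ and in $R_1+R_2$, the shifts by $\pm2$ and $\pm6$ cancel. The coefficient of the shift by $-2$ in $R_1$ or $R_2$ is
\begin{equation*}
\pm\big[h_{2,-2}-(\lambda-\tfrac{10}{9})h_{1,-2}\big]=\mp\tfrac14\big[(m-1)^2-\tfrac19\big],
\end{equation*}
which again vanishes for $m=2/3$ and $m=4/3$. In both $R_1$ and $R_2$ the shift by $-4$ has coefficient $1/16$, and the reflections which accompany these two operators in (\ref{HII}) add up to $2s_3$. The shift by $-4$ in $H$ therefore comes with the factor
\begin{equation}\label{lower}
2h_{3,-4}+\tfrac{1}{16}\big(\tfrac{34}{3}-3\lambda+2s_3\big)
=-\tfrac{3}{16}\big[(m-2)^2-\tfrac{10}{9}-\tfrac23s_3\big],
\end{equation}
applied to the mode of order $m$. At a re-entrant pole, $s_3$ preserves the sector, so it is the reflection $\varphi\mapsto3\pi/2-\varphi$. It multiplies $S_{2k/3}$ by $(-1)^{k+1}$. For $m=2/3$ and $10/3$ we have $s_3=1$ and $(m-2)^2=16/9$. For $m=4/3$ and $8/3$ we have $s_3=-1$ and $(m-2)^2=4/9$. Thus (\ref{lower}) vanishes for the four non-integer orders below $4$.
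\end{proof}

This cancellation leads to the following theorem, which we prove in Section~\ref{sym}.

\begin{thm}\label{hidden}
The operator $H$ maps $\mathscr{E}_\lambda$ into itself, and is symmetric there for the scalar product of $L^2(\Omega)$. Hence $L^2(\Omega)$ has an orthonormal basis of solutions of (\ref{dir}) each of which satisfies $Hu=Eu$ for some real $E$.
\end{thm}

Let $\mathscr{S}(\lambda,E)$ be the space of families $U=(U_A)_{A\in\mathscr{A}}$ of formal series of modes such that $HU=EU$, term by term. This is a system of linear recurrences, whose coefficients are given by Lemma~\ref{ladder}.

\begin{lem}\label{formal}
An element of $\mathscr{S}(\lambda,E)$ is determined by its coefficients of order $m\leq\ell$, those of $C_\ell$ excepted, and these can be chosen freely. The other coefficients are linear in the free ones and polynomial in $(\lambda,E)$. They satisfy (\ref{growth}), locally uniformly in $(\lambda,E)\in\mathbb{C}^2$.
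\end{lem}

\begin{proof}
The part of order $m\geq0$ of $HU=EU$ involves modes of order at most $m+\ell$. By (\ref{actionI}) and (\ref{lower}), those of order $m+\ell$ come with the factor $\pm\frac12[(m+1)^2-\frac19]$ or $-\frac3{16}[(m+2)^2-\frac{10}9-\frac23s_a]$, where $a$ is the axis of the pole. This factor is invertible and does not depend on $(\lambda,E)$. For $m>0$ the equation thus gives the modes of order $m+\ell$. For $m=0$, which only concerns poles lying in $\Omega$, it gives the coefficient of $C_\ell$.

Put $c_m=a_m/\Gamma(m+1)$. By Lemma~\ref{ladder}, for large $m$ the equation reads
\begin{equation*}
c_{m+\ell}=\pm2c_m-c_{m-\ell}+\rho_m,
\end{equation*}
where $\rho_m$ is a combination, with coefficients $O(1/m)$, of the $c_j$ with $m-\ell\leq j<m+\ell$ at the various poles. Written as a first-order system, this recurrence has matrices converging to a limit whose eigenvalues are $\pm1$. In a suitable norm they are eventually of norm at most $1+\epsilon$, which gives (\ref{growth}).
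\end{proof}

\section{Results}\label{results}

By Lemmas~\ref{expansion} and~\ref{formal}, each series $U_A$ converges on $\Omega_A$, whatever $\lambda$ and $E$. It remains to say when these series define a single function.

\begin{defn}
A family $U\in\mathscr{S}(\lambda,E)$ satisfies the \emph{gluing conditions} if, for every octant of $\Omega$ and any two of its vertices $A,B\in\mathscr{A}$, the derivatives of order at most $N$ of $U_A-U_B$ vanish at the centre of the octant. We denote by $M(\lambda,E)$ the matrix of this finite linear system in the free coefficients of Lemma~\ref{formal}.
\end{defn}

The entries of $M$ are entire functions of $(\lambda,E)$, given by explicit series which converge geometrically.

\begin{thm}\label{main}
Let $\mathscr{C}$ be of type {\rm I} or {\rm II}. For $\lambda>0$ and $E\in\mathbb{R}$, expansion at the poles of $\mathscr{A}$ is an isomorphism
\begin{equation*}
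\{u\in\mathscr{E}_\lambda:Hu=Eu\}\longrightarrow\ker M(\lambda,E).
\end{equation*}
Consequently, $\lambda$ is an eigenvalue of (\ref{dir}) if and only if all maximal minors of $M(\lambda,E)$ vanish for some real $E$. Its multiplicity is $\sum_E\dim\ker M(\lambda,E)$, and the corresponding series span $\mathscr{E}_\lambda$.
\end{thm}

For the positive harmonic function of Fichera's cone, we can also eliminate the free coefficients. To state the result, set
\begin{equation*}
g(m)=m^2-\tfrac{16}{9},\qquad
d(m)=2m^2\Big[(m^2-\lambda)^2+\tfrac{25}{9}\big(7m^2+5-6\lambda\big)-1\Big].
\end{equation*}
For $m\in\{\frac23,2,\frac{10}3,\frac{14}3,\ldots\}$, define polynomials $\alpha_m$ in $(\lambda,\mu)$ by
\begin{equation*}
\alpha_{2/3}=\alpha_2=\alpha_{10/3}=1,\qquad g(4)\,\alpha_6=d(2)-\mu-\tfrac{16}{9}\lambda(\lambda-2)
\end{equation*}
and, for $m\neq2$,
\begin{equation}\label{rec}
g(m+2)\,\alpha_{m+4}=\big(d(m)-\mu\big)\alpha_m-g(m-2)\,p_{m-4}p_{m-3}p_{m-2}p_{m-1}\,\alpha_{m-4}.
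\end{equation}
The last term is absent for $m=2/3$ and $m=10/3$, where $g(m-2)=0$. By Lemma~\ref{limits} below, the three limits
\begin{equation*}
L_r(\lambda,\mu)=\lim_{j\to\infty}\frac{(r+4j)^{5/3}\,\alpha_{r+4j}}{\Gamma(r+4j+1)},\qquad r\in\{\tfrac23,2,\tfrac{10}3\},
\end{equation*}
exist for all $(\lambda,\mu)$.

\begin{thm}\label{fichera}
Let $\mathscr{C}=\mathbb{R}^3\setminus[0,\infty[^3$, and let $\lambda=\nu(\nu+1)$ be the first eigenvalue of (\ref{dir}). There is a real $\mu$ such that the $L_r(\lambda,\mu)$ are non-zero and such that, up to a constant factor, the first eigenfunction is
\begin{equation}\label{series}
u=\sum_{r\in\{2/3,\,2,\,10/3\}}\frac{1}{L_r(\lambda,\mu)}\sum_{m\in r+4\mathbb{Z}_+}\alpha_m\,P_\nu^{-m}(\cos\theta)\sin(m\varphi)
\end{equation}
in the sector $\theta<\pi/2$, $0<\varphi<3\pi/2$ at each of $\e_1,\e_2,\e_3$. The pair $(\lambda,\mu)$ satisfies
\begin{equation}\label{two}
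L_{2/3}(\lambda,\mu)=\frac{2^{1/3}}{\pi\sqrt3},\qquad\Phi'(\pi/4)=0,
\end{equation}
where
\begin{equation*}
\Phi(\theta)=\sum_{r}\frac{1}{L_r(\lambda,\mu)}\sum_{m\in r+4\mathbb{Z}_+}m\,\alpha_m\frac{P_\nu^{-m}(\cos\theta)}{\sin\theta}.
\end{equation*}
More precisely, $\Phi(\theta)=\Phi(\pi/2-\theta)$ for all $\theta\in\,]0,\pi/2[$.
\end{thm}

\begin{rem}
{\rm The equations (\ref{two}) are necessary, and we do not claim that each of their solutions is an eigenvalue. The necessary and sufficient condition is that of Theorem~\ref{main}: Fichera's eigenvalue is the least $\lambda>0$ for which $M(\lambda,E)$ has a non-zero kernel for some real $E$. One may restrict to families invariant under permutations. Only seven free coefficients are then left, of orders $2/3,2,10/3$ at $\e_3$ and $0,1,2,3$ at $-\e_3$.}
\end{rem}

\begin{rem}
{\rm The following numerical check plays no role in the proofs. With the known approximation $\nu\approx0.454174$, the first equation of (\ref{two}) gives $\mu\approx2.404$. One then finds $L_{2/3}/L_2\approx0.1744$ and $L_{2/3}/L_{10/3}\approx0.3193$. With these values, $\Phi(\pi/6)$ and $\Phi(\pi/3)$ agree to four significant digits.}
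\end{rem}

Section~\ref{proofmain} contains the proof of Theorem~\ref{main}. Section~\ref{study} is devoted to the complement of an octant: we prove Theorem~\ref{fichera} there, and relate $\nu$ to the number of lattice walks. Theorem~\ref{hidden} is proved last, in Section~\ref{sym}, from Lemmas~\ref{ladder}--\ref{cancel} only.

\section{Proof of Theorem~\ref{main}}\label{proofmain}

By Lemma~\ref{expansion}, the expansions of a joint eigenfunction determine it, belong to $\mathscr{S}(\lambda,E)$ and satisfy the gluing conditions. Conversely, let $U\in\mathscr{S}(\lambda,E)$ satisfy these conditions. We show in three steps that it comes from an element of $\mathscr{E}_\lambda$.

\medskip

\noindent{\it Step 1.} We compute the principal part of $H$. Near a point $P$ of the sphere, take a complex conformal coordinate $\zeta$ vanishing at $P$, and write $D_a=n_a\partial_\zeta+\overline{n_a}\partial_{\overline\zeta}$. Since $\Delta=\sum_aD_a^2$ is a multiple of $\partial_\zeta\partial_{\overline\zeta}$, we have $\sum_an_a^2=0$. Moreover, $n_a$ vanishes only where $D_a$ does, that is, at $\pm\e_a$. Up to mixed derivatives, the part of order $N$ of $H$ is $\sigma\partial_\zeta^N+\overline\sigma\partial_{\overline\zeta}^N$, with
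\begin{equation*}
\sigma=2n_1^2n_2^2\ \text{ in type I},\qquad
\sigma=-\sum_an_a^6=-3(n_1n_2n_3)^2\ \text{ in type II}.
\end{equation*}
In both cases $\sigma$ does not vanish outside $\mathscr{A}$. Note that the terms of (\ref{HII}) containing a reflection have order four only.

\medskip

\noindent{\it Step 2.} We prove that all the differences $U_A-U_B$ appearing in the gluing conditions vanish on their octants. These functions are analytic. If they are not all zero, let $k>N$ be the least of their orders of vanishing at the centres. Let $\delta$ be a difference with order exactly $k$, at a centre $P$.

As $\Lambda\delta=\lambda\delta$, the leading term of $\delta$ is harmonic, say $\operatorname{Re}(\beta\zeta^k)$ with $\beta\neq0$. Subtract the equations $HU=EU$ at $A$ and at $B$. The part of order $N$ of $H$ contributes the leading term
\begin{equation*}
k(k-1)\cdots(k-N+1)\operatorname{Re}\big(\beta\,\sigma(P)\,\zeta^{k-N}\big),
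\end{equation*}
which is not identically zero, because $k>N$ and $\sigma(P)\neq0$. All other contributions involve derivatives of order less than $N$, either of $\delta$ or of another difference composed with a permutation. Since permutations map centres to centres, these contributions are $O(|\zeta|^{k-N+1})$. This is a contradiction.

The $U_A$ therefore define a single function $u$ on $\bigcup_{A\in\mathscr{A}}\Omega_A$, with $\Lambda u=\lambda u$ and $Hu=Eu$. Every side has an endpoint in $\mathscr{A}$, so $u$ vanishes on the sides. In type II the six open hemispheres cover the sphere. Thus $u$ is bounded by Lemma~\ref{expansion}, and $u\in\mathscr{E}_\lambda$.

\medskip

\noindent{\it Step 3.} In type I the hemispheres miss $\pm\e_3$, and we must show that $u$ is bounded near these points. There $\sigma\neq0$. The equation $\Lambda u=\lambda u$ expresses every mixed derivative through derivatives of lower order. Differentiating $Hu=Eu$ once does the same for $\partial_\zeta^5u$ and $\partial_{\overline\zeta}^5u$.

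Along each ray leading to $\pm\e_3$, the derivatives of $u$ of order at most four thus satisfy a linear differential system with uniformly bounded coefficients. They are bounded on the part of a small circle around $\pm\e_3$ which lies in $\Omega$. By Gr\"onwall's lemma they are bounded inside this circle. If the point lies in $\Omega$, it is then a removable singularity. Hence $u\in\mathscr{E}_\lambda$.

This establishes the isomorphism. The other assertions follow from it and from Theorem~\ref{hidden}. \hfill$\square$

\section{Study of the complement of an octant}\label{study}

\noindent{\bf Notation.} In this section $\mathscr{C}=\mathbb{R}^3\setminus[0,\infty[^3$.

\subsection{Asymptotics of the recurrence}

\begin{lem}\label{limits}
The limits $L_r(\lambda,\mu)$ exist for all $(\lambda,\mu)$.
\end{lem}

\begin{proof}
For $c_m=\alpha_m/\Gamma(m+1)$, the recurrence (\ref{rec}) has rational coefficients. After division by $m^6$, and up to errors $O(m^{-3})$ in these coefficients, it reads
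\begin{multline*}
\Big(1+\frac{14}{m}+\frac{695}{9m^2}\Big)c_{m+4}
-\Big(2+\frac{350-36\lambda}{9m^2}\Big)c_m\\
+\Big(1-\frac{14}{m}+\frac{695-36\lambda}{9m^2}\Big)c_{m-4}=0.
\end{multline*}
The characteristic root $1$ is double. On substituting $c_m=m^\gamma$, the terms in $m^{\gamma}$ and $m^{\gamma-1}$ cancel, and the term in $m^{\gamma-2}$ gives the indicial equation $(\gamma+3)^2=16/9$. Its roots are $-5/3$ and $-13/3$. In this situation, when the roots do not differ by an integer, each root $\gamma$ corresponds to a solution equivalent to $m^\gamma$, see \cite[\S2.9(ii)]{DLMF}. Hence $m^{5/3}c_m$ converges along each class modulo $4$.
\end{proof}

\subsection{Proof of Theorem~\ref{fichera}}

The first eigenvalue is simple, with a positive eigenfunction $u$. Thus $u$ is invariant under permutations, and $Hu=Eu$ for some real $E$ by Theorem~\ref{hidden}. The expansions at $\e_1,\e_2,\e_3$ are the same series $\sum_ma_mS_m$. It is symmetric about the bisector, so $m$ runs over the odd multiples of $2/3$. Since $u$ and $\sin(2\varphi/3)$ are positive in the sector, $a_{2/3}\neq0$. We normalize $a_{2/3}=1$.

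\medskip

\noindent{\it Step 1.} We derive the recurrence. On invariant solutions of $\Lambda u=\lambda u$, the operator $H$ equals $\sum_aJ_a^6+(\frac{20}3-\frac32\lambda)\sum_aJ_a^4$ plus a constant. By Lemma~\ref{ladder}, up to a further constant, $16/3$ times this operator maps $Y_m$ to
\begin{equation*}
-g(m-2)Y_{m-4}+d(m)Y_m-g(m+2)\,p_mp_{m+1}p_{m+2}p_{m+3}Y_{m+4}.
\end{equation*}
Let $\mu$ be the corresponding eigenvalue. For $m\neq2$, the coefficient of $S_m$ gives (\ref{rec}) for the $a_m$. For $m=2$ we use $S_{-2}=-\lambda(\lambda-2)S_2$, see (\ref{fold}), and get the relation defining $\alpha_6$. Therefore
\begin{equation}\label{chains}
a_m=a_r\,\alpha_m,\qquad m\in r+4\mathbb{Z}_+,\quad r\in\{\tfrac23,2,\tfrac{10}3\}.
\end{equation}

\medskip

\noindent{\it Step 2.} We find the three constants $a_r$. Use polar coordinates at $\e_3$, with $\varphi=0$ towards $\e_2$. Let $f(\varphi)$ be the restriction of $u$ to the arc $\theta=\pi/2$, $0<\varphi<3\pi/2$. This arc lies in $\Omega$, so $f$ is smooth, and $f(3\pi/2-\varphi)=f(\varphi)$.

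At $\e_2$ the arc prolongs the side joining $\e_1$ to $\e_2$, so it makes an angle $\pi$ with that side. For small $\varphi$, the expansion at $\e_2$ then gives
\begin{equation*}
f(\varphi)=\sum_ma_mP_\nu^{-m}(\cos\varphi)\sin(m\pi)
=\frac{\sqrt3}{2}\,\frac{(\varphi/2)^{2/3}}{\Gamma(5/3)}+f_1(\varphi),
\end{equation*}
where $f_1$ is of class $C^2$ up to $0$ and $f_1(0)=0$. For a smooth cut-off function $\chi$ equal to $1$ near $0$, we have
\begin{equation*}
\int_0^\infty\chi(\varphi)\varphi^{2/3}\sin(m\varphi)\,\dd\varphi
=\Gamma(5/3)\sin(5\pi/6)\,m^{-5/3}+O(m^{-2}).
\end{equation*}
The two ends of the arc contribute equally. What is left of $f$ is of class $C^2$ and vanishes at both ends, so it contributes $O(m^{-2})$. Letting $\theta\to\pi/2$ in the formula for the Fourier coefficients, we obtain
\begin{equation*}
a_mP_\nu^{-m}(0)=\frac{4}{3\pi}\int_0^{3\pi/2}f(\varphi)\sin(m\varphi)\,\dd\varphi
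=\frac{2^{1/3}}{\pi\sqrt3}\,m^{-5/3}+O(m^{-2}).
\end{equation*}
With (\ref{large}) and (\ref{chains}), this yields $a_rL_r(\lambda,\mu)=2^{1/3}/(\pi\sqrt3)$ for each $r$. The non-vanishing of the $L_r$, the expression (\ref{series}) and the first equation of (\ref{two}) follow.

\medskip

\noindent{\it Step 3.} The function $\Phi$ is the normal derivative of (\ref{series}) along the side joining $\e_3$ to $\e_2$. The reflection $s_1$ preserves $u$ and reverses this side. Hence $\Phi(\theta)=\Phi(\pi/2-\theta)$, and $\Phi'(\pi/4)=0$. \hfill$\square$

\subsection{The number of lattice walks}

For completeness, we include the standard coupling argument which transfers the exponent to the lattice. Let $\mathbf 1=(1,1,1)$.

\begin{prop}\label{lattice}
The number of nearest-neighbour walks of length $n$ which start at $-\mathbf 1$ and avoid $\mathbb{Z}_+^3$ is $6^nn^{-\nu/2+o(1)}$, with $\nu$ as in Theorem~\ref{fichera}.
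\end{prop}

\begin{proof}
The survival probability is monotone in $n$, and Poisson variables are exponentially concentrated. We may thus consider instead the continuous-time walk with independent coordinates of rate one. By the Koml\'os--Major--Tusn\'ady approximation \cite{KMT}, if $K$ is large and $L=K\log t$, each coordinate can be coupled with a Brownian motion so that they stay within $L$ of each other up to time $t$, except with probability $O(t^{-2})$. This error is negligible: $\Omega$ contains a hemisphere, so $\nu\leq1$.

If the walk survives, then so does the Brownian motion started at $-(L+1)\mathbf 1$. By (\ref{surv}) and scaling, this has probability of order $(t/L^2)^{-\nu/2}$.

In the other direction, the reflection principle shows that with probability at least $cL^{-3}$, all three coordinates stay negative up to time $L^2$ and end below $-2L$. From there, the walk survives for a time $t$ if the coupled Brownian motion started at $-L\mathbf 1$ does.
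\end{proof}

\section{Invariance of the eigenspaces and symmetry of {\boldmath$H$}}\label{sym}

\begin{proof}[Proof of Theorem~\ref{hidden}]
Let $\mathscr{D}$ be the space of smooth functions on $\Omega$ whose odd reflections across the sides are smooth. It contains $\mathscr{E}_\lambda$. It is stable under the $J_a^2$, which commute with these reflections, and in type II under the $s_a$.

\medskip

\noindent{\it Step 1.} Let $u\in\mathscr{E}_\lambda$. Then $Hu\in\mathscr{D}$ and $\Lambda Hu=\lambda Hu$. By Lemma~\ref{cancel}, on each $\Omega_A$ the function $Hu$ is a series of modes. Its coefficients still satisfy (\ref{growth}), since only factors of polynomial growth have been introduced. Thus $Hu$ is bounded, and $Hu\in\mathscr{E}_\lambda$.

\medskip

\noindent{\it Step 2.} We reduce the symmetry to a local question. Let $\Omega_\epsilon$ be $\Omega$ without the discs of radius $\epsilon$ around the poles. For $f,f'\in\mathscr{D}$, set
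\begin{equation*}
I_\epsilon(f,f')=\int_{\Omega_\epsilon}\big(f'\,Hf-f\,Hf'\big).
\end{equation*}
We have to show that $I_\epsilon(u,v)\to0$ as $\epsilon\to0$, for $u,v\in\mathscr{E}_\lambda$.

The operator $H$ is a sum of terms $Ps$. Here $P$ is a polynomial in the $J_a^2$ which is unchanged when its factors are written in reverse order, and $s$ is the identity or a reflection commuting with $P$. Indeed, the reflection terms of (\ref{HII}) are the $(R_1+R_2+R_3)s_a$ and the $-2R_as_a$.

Moving a factor $J_a^2$ from one function of $\mathscr{D}$ to another leaves no term on the sides, where both functions vanish. So $I_\epsilon(f,f')$ is a sum of integrals over the small circles. The integrands are products, with bounded coefficients, of a derivative of $sf$ and a derivative of $f'$, of total order at most $N-1$. If the derivatives of order $i$ of $f$ and $f'$ are $O(\theta^{m-i})$ and $O(\theta^{m'-i})$ near the poles, we get
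\begin{equation}\label{bound}
I_\epsilon(f,f')=O\big(\epsilon^{m+m'+2-N}\big).
\end{equation}
The reflection terms of (\ref{HII}) satisfy this bound with $N$ replaced by $4$.

Let $\chi$ be a smooth function of the distance $\theta$ to the nearest pole, equal to $1$ near $0$ and to $0$ for $\theta\geq\pi/8$. For small $\epsilon$ we have $I_\epsilon(u,v)=I_\epsilon(\chi u,\chi v)$. By (\ref{bound}), the parts of the expansions of order greater than $6$ do not contribute to the limit. It is thus enough to take for $f$ and $f'$ the products of $\chi$ with two modes, of orders $m$ and $m'$, each supported near a single pole.

\medskip

\noindent{\it Step 3.} If $m$ and $m'$ are integers, all derivatives of $f$ and $f'$ are bounded, and $I_\epsilon(f,f')=O(\epsilon)$.

Suppose now that $m$ is not an integer. The expansion into paths in the proof of Lemma~\ref{ladder} used only the commutation relations. On any function of $\theta$ times $\exp(\imath m\varphi)$, the shift by $-n<0$ in $J_1^{2k}$ therefore acts as $J_-^{n}h_{k,-n}(m)$, with $\lambda$ replaced by $\Lambda$. The factors which vanish in the proof of Lemma~\ref{cancel} do not contain $\lambda$, so they also vanish on $f$. Hence $Hf$ involves only the functions $\sin(j\varphi)$ with $j\in m+2\mathbb{Z}$ and $j>0$.

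The same holds for $f'$ if $m'$ is not an integer. Otherwise $Hf'$ has only integer frequencies. By orthogonality in $\varphi$, we have $I_\epsilon(f,f')=0$ unless $m'\in m+2\mathbb{Z}$. Three cases are left.
\begin{enumerate}
\item If $|m-m'|\geq4$, then $m+m'>4$, and (\ref{bound}) tends to $0$.

\item If $|m-m'|=2$, then $m+m'>2$, and (\ref{bound}) settles type I as well as the reflection terms in type II. The rest of (\ref{HII}) only produces from $f$ the frequencies $m$ and $|m\pm4|$. None of them is $m'$, because $m$ is not an integer. The same is true with $f$ and $f'$ exchanged, so this part contributes nothing.

\item Let $m=m'$. In type I with two distinct poles, and in type II with two poles that no permutation exchanges, the integrand of $I_\epsilon$ is zero. Otherwise $f'$ is a multiple of $sf$, where $s$ is the identity or one of the $s_a$. Since $s$ is an involution which preserves $\Omega_\epsilon$ and commutes with $H$, we have $I_\epsilon(f,sf)=0$.
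\end{enumerate}
Thus $H$ is symmetric on $\mathscr{E}_\lambda$. Diagonalizing it on each eigenspace gives the last assertion.
\end{proof}

\end{document}
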